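\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\Omegat}{\widetilde{\Omega}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\inner}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\polylog}{polylog}

\title{Semidefinite Programming in One Pass over an Adversarial Stream}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Price and Xun showed that one pass and $\Ot(d)$ space suffice to find the top
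eigenvector of a worst-case stream of vectors in $\R^d$, given a
polylogarithmic spectral ratio. The top eigenvector is the simplest
semidefinite program. Solvers for richer programs reweight the data many times
and reread it after each reweighting. Is the rereading needed? With $N$ a bound
on the dimensions and entries of the input, we prove:
\begin{itemize}
\item Packing and covering semidefinite programs whose constraints arrive one
  at a time can be $O(\log^6 N)$-approximated in one pass, $\Ot(d)$ bits, and
  near-linear time.
\item For all $p\ge2\ge q$, the $\ell_p\to\ell_q$ norm of a stream of rows can
  be $O(\log^9N)$-approximated, with a witness vector, in one pass and $\Ot(d)$
  bits. This includes the cut norm and the value of Grothendieck's semidefinite
  program.
\item For $p\ge2$ and $2<q<\infty$, a polylogarithmic approximation takes
  $\Omegat(d^{q/2})$ bits.
\end{itemize}
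Nothing is assumed about the spectrum or the order of arrival. Both algorithms
run all rounds of an adaptive reweighting scheme at the same time, using the
lower triangular half of the Gram matrix in place of the whole.
\end{abstract}

\section{Introduction}

Many basic tasks on high-dimensional data are semidefinite programs (SDPs). The
smallest example is PCA: given $X\in\R^{n\times d}$, maximize $\inner{X^TX,Y}$
over positive semidefinite $Y$ of trace one. Two standard families extend it.
The first replaces one covariance matrix by many. Given $d\times d$ matrices
$A_1,\dots,A_m\succeq0$ and values $b_i>0$, the \emph{packing} and
\emph{covering} programs are
\begin{equation}\label{eq:sdp}
  \max\Big\{\sum_i b_iw_i : w\ge0,\ \sum_i w_iA_i\preceq I\Big\}
  =\min\big\{\tr Y : Y\succeq0,\ \inner{A_i,Y}\ge b_i\ \ \forall i\big\}.
\end{equation}
The second keeps one matrix and changes the geometry, asking for
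\[
  \norm{X}_{p\to q}=\max_{v\ne0}\frac{\norm{Xv}_q}{\norm{v}_p}.
\]
For $p\ge2\ge q$, Grothendieck's inequality places this within a constant
factor of its semidefinite relaxation. The case $p=\infty$, $q=1$ is within a
factor $4$ of the cut norm~\cite{AN06}.

The fast way to solve such programs is reweighting. One runs the power method
to find the directions in which the weighted data is too large, lowers the
weight of the data responsible, and repeats. For~\eqref{eq:sdp},
polylogarithmically many rounds suffice~\cite{JY11,PTZ12,ALO16}. Each round
reads the whole input, and cannot start until the previous round has finished.

Now suppose that the input is a stream and that we have room for only a few
vectors. If the data is iid, each round can use fresh samples, as in the
streaming filters of~\cite{DKPP22}. In an adversarial stream, the data seen by
one round need not resemble the data seen by the next. Price and
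Xun~\cite{PX24} showed that a single eigenvector computation survives this:
Oja's algorithm works in $\Ot(d)$ space once $\lambda_1/\lambda_2$ is a large
multiple of $\log n\log d$. A solver, however, needs many such computations,
each on data weighted by the answers to the earlier ones. This leads to the
following question.

\begin{quote}
\emph{Is near-linear space in one adversarial pass special to eigenvectors, or
does it extend to semidefinite programming?}
\end{quote}

\subsection{Our results}

It extends to both families. Throughout, the stream consists of $n$ integer
rows $x_t\in\R^d$ and is fixed before the algorithm draws its random bits. We
are given a power of two $N\ge2$ that bounds $n$, $d$, and the magnitude of all
input integers. The notation $\Ot$ hides powers of $\log N$, and high
probability means probability $1-N^{-10}$.

For~\eqref{eq:sdp}, constraint $i$ is a positive integer $b_i$ together with a
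consecutive block of nonzero rows, and $A_i=\sum x_tx_t^T$ over that block. A
block may be far too long to store.

\begin{theorem}[Packing and covering]\label{thm:sdp}
There is a one-pass algorithm using $\Ot(d)$ bits that outputs a weight
$w_i\ge0$ as soon as constraint $i$ ends, and a matrix
$U\in\R^{d\times O(\log N)}$ when the stream ends. With high probability,
$Y=UU^T$ and $w$ satisfy
\[
  \sum_i w_iA_i\preceq I,\qquad \inner{A_i,Y}\ge b_i\ \ \forall i,\qquad
  \tr Y\le O(\log^6N)\sum_i b_iw_i .
\]
The running time is $\Ot(d+\mathrm{nnz})$, where $\mathrm{nnz}$ counts the
nonzero entries of the rows.
\end{theorem}

By weak duality, both solutions are $O(\log^6N)$-approximate. As an example,
take max-min fair PCA~\cite{TSSMV19}, where $A_i$ is the covariance of the
$i$th group and $b_i=1$. The span of $U$ has dimension $O(\log N)$, and every
group has variance at least
$\Omega(\log^{-6}N)\cdot\max_{\norm v=1}\min_i v^TA_iv$ in it.

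The blocks must be consecutive. If they may interleave, then diagonal instances
encode the estimation of set cover size, up to a logarithmic factor, and a
polylogarithmic approximation needs $\Omegat(md)$ bits~\cite{AKL16}.

\paragraph{Grothendieck's program.}
The second family calls for reweighting columns as well as rows, although no
column is complete before the stream ends.

\begin{theorem}[Operator norms]\label{thm:pq}
Let $1\le q\le2\le p\le\infty$. There is a one-pass algorithm using $\Ot(d)$
bits that reads the rows of $X$ and, with high probability, outputs a vector
$v\neq0$ with
\[
  \frac{\norm{Xv}_q}{\norm v_p}\ge\frac{\norm X_{p\to q}}{O(\log^9N)},
\]
along with an estimate of this ratio within a factor $2$. The constants do not
depend on $p$ or $q$.
\end{theorem}

This covers $\ell_1$-PCA ($2\to1$), positive semidefinite quadratic
maximization over the cube ($\infty\to2$), and the cut norm ($\infty\to1$). For
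instance, from the adjacency lists of a $d$-vertex graph we can approximate its
discrepancy $\max_{S,T}\big|e(S,T)-|S||T|/2\big|$ \emph{multiplicatively} in
$\Ot(d)$ bits. A cut sparsifier of that size guarantees only additive error
$d^2/\polylog d$, while the discrepancy can be as small as $O(d^{3/2})$.

\paragraph{Lower bound for $q>2$.}
For $p\ge2$ and finite $q$, Theorem~\ref{thm:pq} covers exactly the exponents
for which such a result is possible.

\begin{theorem}[Lower bound]\label{thm:lower}
Let $2\le p\le\infty$ and $2<q<\infty$. A one-pass algorithm that estimates
$\norm X_{p\to q}$ within a factor $\alpha$ with probability $2/3$, for sign
matrices with $O(d^{q/2})$ rows, uses $\Omega_q(d^{q/2}/\alpha^{2q})$ bits.
\end{theorem}

Table~\ref{tab:results} compares these results with earlier ones. We know of no
previous one-pass algorithm for~\eqref{eq:sdp} or for the cut norm with a
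polylogarithmic approximation and $d^{2-\Omega(1)}$ space. We do not determine
the best power of $\log N$ in either approximation factor, and the power hidden
in the space bounds is large. Algorithms that commit to $w_i$ online, as ours
does, must lose a logarithmic factor even for linear programs~\cite{BN09}.

\begin{table}[ht]
\centering\small
\begin{tabular}{|l|c|c|c|c|}
\hline
Problem & Passes & Space & Approximation & Citation\\
\hline\hline
Packing/covering LP & 1 & $\Ot(d)$ & $O(\log N)$ & \cite{BN09}\\
Packing/covering SDP & $\polylog N$ & $\Ot(d+m)$ & $O(1)$ & via \cite{PTZ12,ALO16}\\
Packing/covering SDP & 1 & $\Ot(d)$ & $O(\log^6N)$ & Theorem~\ref{thm:sdp}\\
\hline\hline
$p\to q$ norm, $p\ge2\ge q$ & 1 & $\Ot(d^2)$ & $O(1)$ & via \cite{CP15}\\
$p\to q$ norm, $p\ge2\ge q$ & 1 & $\Ot(d)$ & $O(\log^9N)$ & Theorem~\ref{thm:pq}\\
$p\to q$ norm, $p\ge2$, $2<q<\infty$ & 1 & $\Omegat(d^{q/2})$ & $\polylog N$ & Theorem~\ref{thm:lower}\\
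\hline
\end{tabular}
\caption{Guarantees for adversarially ordered streams. The last row is a lower bound.}
\label{tab:results}
\end{table}

\subsection{Related Work}

Our starting point is the work of Price and Xun~\cite{PX24}. Kacham and
Woodruff~\cite{KW24} lowered the spectral ratio it needs to $O(\log^2d)$ and
studied random order. Those papers bound the angle to the top eigenvector under
a gap assumption. We bound objective values without one, so our results do not
subsume theirs. The dyadic argument of Section~\ref{sec:seq} is the
Rademacher--Menshov argument, which Price and Xun also use. The logarithmic
bound on triangular truncation that it gives is classical~\cite{KP70}.

Buzaglo, Garber, Hazan and Shamir~\cite{BGHS26} recently obtained nearly
optimal regret for online PCA in linear memory, by treating Oja's matrix
product as an analytic function of the step size. Our Lemma~\ref{lem:growth}
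shares that viewpoint. It concerns nonsymmetric factors, and uses Markov's
inequality as in the polynomial method~\cite{NS94}. Their regret bound needs
gains that are independent of the learner's iterate, so it does not directly
give a solver, whose gains are chosen in response to that iterate.

Online SDPs have been studied with unrestricted memory, in a model where the
right-hand side grows over time~\cite{EKN16}. General SDPs can be solved
accurately with about $\sqrt d$ passes and $\Ot(d^2+m^2)$ space~\cite{SYZ23}.
Adil and Saranurak~\cite{AS24} maintain a top eigenvector under decreasing
updates, as a step toward dynamic positive SDPs. Linear sketches for $p\to q$
norms are studied in~\cite{KMW18}. Already for $p=q=2$, an $\alpha$-approximate
linear sketch needs dimension $\Omega(d^2/\alpha^4)$~\cite{LW16}.

We also use three known algorithmic ideas: discarding data according to
sketched spectral scores~\cite{DHL19,DKPP22}, giving each round of adaptivity
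an independent sketch~\cite{BJWY20}, and certifying an operator norm by a
diagonal scaling, known as Grothendieck factorization~\cite{Tro09}.

\section{Proof Overview}

\subsection{Packing and covering}

The task reduces to \emph{halving}. We are given a set $S$ of constraints with
$\norm{\sum_{i\in S}A_i}\le\Lambda$. We must discard some of them so that the
norm falls to $\Lambda/2$, and produce a matrix $Y$ of small trace that
satisfies all the discarded ones. After $O(\log N)$ halvings nothing is left.
The matrices $Y$ then add up to a covering solution, and the surviving sets
average to a packing solution.

With many passes, we would repeatedly multiply by the Gram matrix $XX^T$ and
discard the constraints whose coordinates become large. One pass does not allow
even one such multiplication, since entry $t$ of $XX^Tu$ depends on later rows.
It does allow multiplication by the lower triangular half $L$ of $XX^T$:
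\[
  (Lu)_t=\Big\langle x_t,\sum_{t'\le t}u_{t'}x_{t'}\Big\rangle .
\]
This takes one vector of memory, and entry $t$ is available at time $t$. We can
therefore feed it to a second multiplication, then to a third, discarding
constraints in between. We call each multiplication a \emph{layer}. Information
flows only from earlier layers to later ones. So if each layer makes its
decisions with its own sketch, no sketch is ever applied to data that depends
on it.

The difficulty is to show that this achieves anything. The eigenvalues of $L$
are just the numbers $\norm{x_t}^2$. Moreover, each layer has a different
matrix $L_j$, and discarding a row can increase the later entries of a product
by removing a cancellation. We use the fact that $u^TL_ju\ge0$ for all $u$,
whatever was discarded. For a unit vector $u$ supported on the rows that
survive all $J$ layers, consider the polynomial
\[
  f(\zeta)=u^T(I+\eta\zeta L_{J-1})\cdots(I+\eta\zeta L_0)u .
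\]
For negative $\zeta$ each factor is almost a contraction, so $f$ is bounded
there. Discarding keeps the coefficients of $f$ below $N^{O(1)}$, so near the
origin $f$ is close to a polynomial of degree $O(\log N)$. A bounded polynomial
of that degree has derivative $O(\log^2N)$. But
$f'(0)\ge\frac12\eta J\norm{X^Tu}^2$. Hence the surviving rows have small
spectral norm.

The matrix $Y$ comes from the running sums inside the layers. A constraint is
discarded because it is large on these sums when it arrives. Each running sum
is made of $O(\log N)$ dyadic increments, so one matrix, built from the outer
products of all the increments, serves for all times.

\subsection{Operator norms}

Here we look for row and column scalings under which $X$ has small spectral
norm. A row or column whose coordinates become large is divided by a bigger
scale instead of being discarded. The past entries of a column cannot be
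changed, so we end the column and open a new one at the bigger scale. The
argument above again halves the spectral norm. If too many rows or columns are
rescaled, then a random combination of the running sums gives a vector $v$ with
$\norm{Xv}_q/\norm v_p$ large. Otherwise the scalings stay small, and by
H\"older's inequality $\norm X_{p\to q}$ is small.

\section{Upper Bound for Packing and Covering}\label{sec:sdp}

\paragraph{Setup.}
Append zero rows so that there are exactly $N$, and let $h=1+\log_2N$. Each
time $t\in[N]$ lies in exactly $h$ dyadic intervals. Each prefix of $[N]$ is a
disjoint union of at most $h$ of them, and each interval of at most $2h$. The
letter $I$, when used as an index, ranges over dyadic intervals.

We write $M_t$ for row $t$ of a matrix $M$, and $\norm M$ for the spectral
norm. Some matrices have entries that are real polynomials in a formal variable
$\zeta$. We view these as arrays of coefficients, and write $|B|$ for the
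Euclidean norm of all coefficients of all entries of $B$. Multiplying by
$\zeta$ preserves $|B|$. For a real matrix $M$ with $N$ rows, define
\[
  L(M)_{t,t'}=\inner{M_t,M_{t'}}\,\one[t'\le t].
\]

Our algorithms make decisions by \emph{testing} a quantity $\sigma$ against a
cap $\rho$. A test may pass only if $\sigma\le\rho$, and may fail only if
$\sigma>\rho/4$. The analysis holds for any outcomes that obey this rule.
Section~\ref{sec:stream} implements the tests in a stream.

\subsection{Dyadic Sums}\label{sec:seq}

A \emph{path} is a sequence $z(0)=0,z(1),\dots,z(N)$ in a Euclidean space. Put
\[
  \Delta_Iz=z(\max I)-z(\min I-1),\qquad
  [z]_t^2=\sum_{I\subseteq[1,t]}|\Delta_Iz|^2,\qquad [z]=[z]_N .
\]
If the $z(t)$ are matrices, let $\D z$ be the matrix formed by placing all the
$\Delta_Iz$ side by side, so that $|\D z|=[z]$.

\begin{lemma}\label{lem:path}
Let $z$ be a path.
\begin{enumerate}
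\item[(a)] $|z(t')|^2\le h[z]_t^2$ for all $t'\le t$.
\item[(b)] If $z'(t)=z(t)\one[t\le e]$, then $[z']\le2h[z]_e$.
\item[(c)] If $z'$ takes the same steps as $z$ during an interval $E$ and is
  otherwise stationary, then $[z']\le3h[z]$.
\item[(d)] If $z(t)=\sum_{t'\le t}M_{t'}^TF_{t'}$, then
  $[z]^2\le h\norm M^2|F|^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), split $[1,t']$ into dyadic intervals and apply Cauchy--Schwarz.

For (b), intervals inside $[1,e]$ contribute $[z]_e^2$. At most $h$ intervals
contain $e+1$, and each contributes $|z(\min I-1)|^2\le h[z]_e^2$. The rest
contribute nothing.

For (c), intervals inside $E$ contribute at most $[z]^2$. At most $2h$
intervals meet both $E$ and its complement. Splitting $I\cap E$ into dyadic
intervals shows that each contributes at most $2h[z]^2$.

For (d), we have $|\Delta_Iz|^2\le\norm M^2\sum_{t\in I}|F_t|^2$. Sum over $I$.
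\end{proof}

\begin{lemma}\label{lem:L}
Let $M$ be a real matrix with $N$ rows.
\begin{enumerate}
\item[(a)] $u^TL(M)u\ge\frac12\norm{M^Tu}^2$ for all $u\in\R^N$.
\item[(b)] $\norm{L(M)}\le h\norm M^2$.
\item[(c)] If $M'_{tc}=M_{tc}\one[t\le e_c]$ for arbitrary times $e_c$, then
  $\norm{M'}\le h\norm M$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) holds because $L(M)+L(M)^T$ is $MM^T$ plus a nonnegative diagonal
matrix. For the rest, let $u$ be a unit vector and
$z(t)=\sum_{t'\le t}M_{t'}^Tu_{t'}$, so that $[z]^2\le h\norm M^2$. By
Lemma~\ref{lem:path}(a),
\begin{align*}
  \norm{L(M)u}^2&=\sum_t|M_tz(t)|^2\le h\sum_t|M_t\D z|^2
     \le h\norm M^2[z]^2\le h^2\norm M^4,\\
  \norm{M'^Tu}^2&=\sum_c z_c(e_c)^2\le h\sum_c[z_c]^2=h[z]^2\le h^2\norm M^2.
  \qedhere
\end{align*}
\end{proof}

\subsection{The Growth Lemma}

The next lemma assumes no relation among the matrices $M_j$. This is what
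allows them to be chosen adaptively.

\begin{lemma}[Slow growth implies small norm]\label{lem:growth}
Let $M_0,\dots,M_{J-1}$ have $N$ rows and satisfy $\norm{M_j}^2\le\Lambda$. Let
$\eta>0$ satisfy $J(\eta h\Lambda)^2\le1$, let $u$ be a unit vector, and put
\[
  f(\zeta)=u^T\big(I+\eta\zeta L(M_{J-1})\big)\cdots\big(I+\eta\zeta L(M_0)\big)u .
\]
If every coefficient of $f$ has magnitude at most $2^D$, for an integer
$D\ge1$, then
\[
  \eta\sum_{j<J}\norm{M_j^Tu}^2\le24D^2 .
\]
\end{lemma}
\begin{proof}
Let $\zeta\in[-1/2,0]$ and $L=L(M_j)$. By Lemma~\ref{lem:L}(a) and (b), every
$y\in\R^N$ has
\[
  \norm{(I+\eta\zeta L)y}^2=\norm y^2+2\eta\zeta\,y^TLy+\eta^2\zeta^2\norm{Ly}^2
  \le(1+1/J)\norm y^2 .
\]
So $|f|\le\sqrt e<2$ on $[-1/2,0]$. Let $f_D$ consist of the terms of $f$ of
degree at most $D$. On the same interval
$|f-f_D|\le\sum_{k>D}2^{D-k}=1$, and hence $|f_D|\le3$. Markov's inequality
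(Fact~\ref{fact:markov}) gives $f'(0)=f_D'(0)\le12D^2$. On the other hand,
Lemma~\ref{lem:L}(a) gives
\[
  f'(0)=\eta\sum_{j<J}u^TL(M_j)u\ge\frac\eta2\sum_{j<J}\norm{M_j^Tu}^2 .\qedhere
\]
\end{proof}

\subsection{Halving the Norm}

For a set $S$ of constraints, let $b(S)=\sum_{i\in S}b_i$, and let $X_S$ be $X$
with all rows outside these constraints set to zero. Then
$X_S^TX_S=\sum_{i\in S}A_i$. We write $t\in i$ when row $t$ belongs to
constraint $i$, and $t\in S$ when it belongs to a constraint in $S$.

\begin{algorithm}[ht]
\caption{One phase. In the stream, all iterations of the loop run concurrently.}
\label{alg:halve}
\begin{algorithmic}
\Procedure{Halve}{$S$, $\Lambda$}
\State $T\gets192h^2$,\quad $J\gets T^2h^2$,\quad $\eta\gets T/(J\Lambda)$,\quad
       $\tau_j\gets N2^{\lfloor jh/J\rfloor}$.
\State $S_0\gets S$,\quad $F_0\gets I_N$.
\For{$j=1,\dots,J$}
  \State $F_j\gets\big(I+\eta\zeta L(X_{S_{j-1}})\big)F_{j-1}$.
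  \State For each $i\in S_{j-1}$, test
         $\sigma_j(i)=\sum_{t\in i}|(F_j-I)_t|^2$ against the cap $b_i\tau_j$.
  \State $S_j\gets$ the constraints that pass.
\EndFor
\State \Return $S_J$.
\EndProcedure
\end{algorithmic}
\end{algorithm}

Define the paths $Z_j(t)=\sum_{t'\le t,\ t'\in S_j}x_{t'}(F_j)_{t'}$, whose
values have $d$ rows. Viewing $\D Z_j$ as a real matrix with $d$ rows, let
\begin{equation}\label{eq:Y}
  Y=8\eta^2J\sum_{j<J}\tau_j^{-1}(\D Z_j)(\D Z_j)^T .
\end{equation}

\begin{lemma}\label{lem:halve}
Suppose that $\norm{X_S}^2\le\Lambda$. Then Algorithm~\ref{alg:halve} satisfies:
\begin{enumerate}
\item[(a)] $\norm{X_{S_J}}^2\le\Lambda/2$;
\item[(b)] $\inner{A_i,Y}\ge b_i$ for every $i\in S\setminus S_J$;
\item[(c)] $\tr Y\le16T^2h\cdot b(S)/\Lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $S$ is nonempty, so $1\le b(S)\le N^2$. The constant
coefficient of $F_j$ is $I$, and each $i\in S_j$ has
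$\sigma_j(i)\le b_i\tau_j$. Therefore
\begin{equation}\label{eq:energy}
  \sum_{t\in S_j}|(F_j)_t|^2\le N+\tau_jb(S)\le2\tau_jb(S).
\end{equation}

For (a), let $u$ be a unit vector supported on the rows of $S_J$.
By~\eqref{eq:energy}, each coefficient of $u^TF_Ju$ has magnitude at most
$(2\cdot N2^h\cdot N^2)^{1/2}\le2^{2h}$. We also have
$J(\eta h\Lambda)^2=1$, and $X_{S_j}^Tu=X_{S_J}^Tu$ for all $j$.
Lemma~\ref{lem:growth} with $D=2h$ gives
$\eta J\norm{X_{S_J}^Tu}^2\le96h^2$. Since $\eta J=192h^2/\Lambda$, this proves
(a).

For (b), suppose that $i$ fails in layer $j$. It belongs to
$S_0,\dots,S_{j-1}$, so each row $t\in i$ has
\[
  (F_j-I)_t=\eta\zeta\sum_{l<j}x_t^TZ_l(t).
\]
The caps double every $J/h$ layers, so $\sum_{l<j}\tau_l\le2(J/h)\tau_j$. By
Cauchy--Schwarz, followed by Lemma~\ref{lem:path}(a) for the paths $x_t^TZ_l$,
\[
  |(F_j-I)_t|^2
  \le\eta^2\cdot\frac{2J\tau_j}h\sum_{l<j}\frac{|x_t^TZ_l(t)|^2}{\tau_l}
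  \le2\eta^2J\tau_j\sum_{l<J}\frac{|x_t^T\D Z_l|^2}{\tau_l}
  =\frac{\tau_j}4\,x_t^TYx_t .
\]
Summing over $t\in i$ gives
$b_i\tau_j/4<\sigma_j(i)\le\tau_j\inner{A_i,Y}/4$.

For (c), Lemma~\ref{lem:path}(d) and~\eqref{eq:energy} give
$[Z_j]^2\le2h\Lambda\tau_jb(S)$. Hence
$\tr Y\le16\eta^2J^2h\Lambda\,b(S)$, as claimed.
\end{proof}

\subsection{Implementation in One Pass}\label{sec:stream}

Let $Q=Ch$ for a large constant $C$, and let $\Omega\in\{\pm1\}^{N\times Q}$ be
uniformly random. By Fact~\ref{fact:jl}, a fixed array $B$ of size $N^{O(1)}$
with $N$ columns has $|B\Omega|^2/Q=(1\pm0.1)|B|^2$, except with probability
$N^{-\Omega(C)}$. Comparing this estimate with half the cap is then a valid
test of $|B|^2$. We now explain how to run $O(h)$ phases, each on the output of
the previous one, in a single pass.

\paragraph{Sketching the layers.}
A \emph{copy} of a phase has its own matrix $\Omega$, and stores
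$W_j=Z_j(t)\Omega$ for all $j<J$. When row $t$ arrives, it draws
$f_0=\Omega_t$. Then for $j=0,\dots,J-1$ it performs
\[
  W_j\gets W_j+x_tf_j,\qquad f_{j+1}\gets f_j+\eta\zeta\,x_t^TW_j
\]
if $t\in S_j$, and sets $f_{j+1}\gets f_j$ otherwise. By induction,
$f_j=(F_j\Omega)_t$. The row $\Omega_t$ is not needed again. A copy holds
$O(dQJ^2)$ numbers, and row $t$ touches only the rows of $W_j$ in the support
of $x_t$.

\paragraph{Independence.}
Call the tests of one layer of one phase a \emph{round}, and order the rounds
by phase and then by layer. Each round gets its own copy, which estimates
$\sigma_j(i)$ by $\sum_{t\in i}|f_j-f_0|^2/Q$. The quantities tested in a round
are functions of the input and of the outcomes of \emph{earlier} rounds. They
are therefore independent of that round's $\Omega$. By a union bound, all tests
are valid with high probability.

\paragraph{Long constraints.}
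The tests of constraint $i$ finish only at its last row. Until then, all copies
proceed as though $i$ belongs to every set $S_j$ of every phase, and save the
old value of each memory location that they change for the first time. When the
constraint ends, we find the first round that it fails. We then undo its
updates for the set defined by that round and for all later sets. This is
correct because the tests up to that round, and the updates for earlier sets,
do not depend on membership in those sets. It costs $\Ot(d)$ more space.

\paragraph{Sketching a path.}
Let $V$ be a path of $d\times N$ matrices with polynomial entries of degree at
most $J$, such as $Z_j$. Suppose that $V$ is determined by the input and the
test outcomes, and that a copy can maintain $V(t)\Omega$. Take a fresh copy
that is used for no test, and regard $V(t)\Omega$ as a real
$d\times Q(J+1)$ matrix. For each $I$, draw a $Q(J+1)\times Q$ sign matrix
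$\Xi_I$ when $I$ begins and forget it when $I$ ends. We can maintain the
$d\times Q$ matrix
\begin{equation}\label{eq:Pi}
  (\D V)\Pi:=\frac1Q\sum_I(\Delta_IV)\Omega\,\Xi_I
  =\frac1Q\sum_t\big(V(t)-V(t-1)\big)\Omega\sum_{I\ni t}\Xi_I .
\end{equation}
Here $\Pi$ is a random linear map on rows, independent of $V$. By two
applications of Fact~\ref{fact:jl}, with high probability it preserves the
lengths of any $N^{O(1)}$ fixed rows within a factor $2$.

\paragraph{Precision.}
The updates use only sums and products of signs, input entries and $\eta$, and
each product has $O(J)$ factors. All stored values are thus rationals of
$\polylog N$ bits over a common denominator, and we compute with them exactly.

\subsection{Proof of Theorem~\ref{thm:sdp}}

Let $\Lambda_\ell=2^{4h-\ell}$, let $S^{(0)}$ contain all constraints, and let
$S^{(\ell+1)}=\textsc{Halve}(S^{(\ell)},\Lambda_\ell)$ for $\ell=0,\dots,4h$.
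Initially $\norm X^2\le N^4\le\Lambda_0$, so Lemma~\ref{lem:halve}(a) gives
$\sum_{i\in S^{(\ell)}}A_i\preceq\Lambda_\ell I$ for all $\ell$. The weights
\[
  w_i=\frac1{4h+1}\sum_{\ell=0}^{4h}\frac{\one[i\in S^{(\ell)}]}{\Lambda_\ell}
\]
therefore satisfy $\sum_iw_iA_i\preceq I$, and $w_i$ is known when constraint
$i$ ends.

The rows are nonzero integer vectors, so each $\norm{A_i}\ge1$ and
$S^{(4h+1)}$ is empty. Let $Y$ be the sum of the matrices~\eqref{eq:Y} over all
phases. Every constraint is discarded in some phase, so $\inner{A_i,Y}\ge b_i$
for all $i$. Moreover,
\[
  \tr Y\le16T^2h\sum_\ell\frac{b(S^{(\ell)})}{\Lambda_\ell}
  =16T^2h(4h+1)\sum_ib_iw_i=O(h^6)\sum_ib_iw_i .
\]

It remains to output a factor. Replace each $\D Z_j$ in~\eqref{eq:Y} by its
sketch~\eqref{eq:Pi}, and round its scalar weight up to a power of $4$. With
high probability, this changes $\tr Y$ and each $x_t^TYx_t$ by at most a
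constant factor. The result has an explicit factor with $\polylog N$ columns,
and one more use of Fact~\ref{fact:jl} reduces this to $Q$ columns. Scaling up
by a constant restores feasibility. There are $\polylog N$ copies in all, each
using $\Ot(d)$ bits and $\Ot(1)$ time per nonzero entry. \qed

\section{Upper Bound for Operator Norms}\label{sec:pq}

We keep the notation of Section~\ref{sec:sdp}. Changing $1/p$ or $1/q$ by at
most $1/h$ changes vector norms by a factor of at most $N^{1/h}\le2$. So, in
the search for $v$, we may assume that
\[
  \frac1q=\frac12+\frac1r,\qquad\frac1p=\frac12-\frac1s,\qquad r,s\in[2,h].
\]
Let $p',q'$ be the conjugate exponents. Write $\norm B_{(q)}$ for the $\ell_q$
norm of the sequence of row lengths $|B_t|$. We prove the following for each
guess $\Gamma\in\{1,2,4,\dots,N^3\}$.

\begin{proposition}\label{prop:guess}
In one pass and $\Ot(d)$ bits we can compute $\polylog N$ \emph{candidates}
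$v\in\R^d$ such that the following holds with high probability. If every
candidate has $\norm{Xv}_q\le\Gamma\norm v_p$, then
$\norm X_{p\to q}=O(h^9\Gamma)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:pq}]
Assume $X\ne0$. Run all guesses in parallel, and add as a candidate the basis
vector of one nonzero column. The best ratio $\gamma=\norm{Xv}_q/\norm v_p$
among all candidates then lies in $[1,N^3]$. The guess
$\Gamma\in[\gamma,2\gamma)$ shows that $\norm X_{p\to q}=O(h^9\gamma)$.
Independently, maintain $GX$ for the sketch $G$ of Fact~\ref{fact:stable},
drawing column $t$ of $G$ at time $t$. This estimates $\norm{Xv}_q$ within a
factor $2$ for all candidates. Output the one with the best estimated ratio.
\end{proof}

From now on we replace $X$ by $X/\Gamma$, so that the guess is $1$.

\subsection{Scalings and Phases}

Let $H=4h$, $K=12h$ and $\beta_k=K^k/N$. A \emph{scaling} consists of a number
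$a_t>0$ for each row and a nondecreasing \emph{level}
$k_c:[N]\to\{0,\dots,H\}$ for each column. It defines a matrix $M$ with columns
indexed by pairs $\kappa=(c,k)$:
\[
  M_{t,(c,k)}=\frac{X_{tc}}{a_t\beta_k}\,\one[k_c(t)=k].
\]
We start with $a_t=1/N$, $k_c\equiv0$ and $\Lambda=N^8$, so that
$\norm M^2\le\Lambda$. Set
\[
  g=8Q\sqrt h,\qquad T=768h^4,\qquad J=T^2h^6,\qquad
  \Lambda_*=16h^2(H+1)^2g^2T=O(h^{11}).
\]
While $\Lambda\ge\Lambda_*$, we run the following phase and divide $\Lambda$ by
$4$. There are at most $H$ phases.

\paragraph{One phase.}
Let $\theta=T/\Lambda$, $\eta=\theta/J$ and $F_0=2^{-h}I_N$. For
$j=0,\dots,J$, do the following, stopping after step~1 when $j=J$.
\begin{enumerate}
\item Test $|(F_j)_t|^2$ against $a_t^r$ for every row $t$. Let $R_j$ be the
  set of rows that pass.
\item For each $\kappa=(c,k)$, let
  $z_{j,\kappa}(t)=\sum_{t'\le t,\ t'\in R_j}M_{t'\kappa}(F_j)_{t'}$. At each
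  time $t$, test $\theta[z_{j,\kappa}]_t^2$ against $\beta_k^s$. Let
  $e_{j,\kappa}$ be the time just before the first failure, or $N$ if there is
  none.
\item Let $(M_j)_{t\kappa}=M_{t\kappa}\one[t\in R_j]\one[t\le e_{j,\kappa}]$ and
  $F_{j+1}=(I+\eta\zeta L(M_j))F_j$.
\end{enumerate}
Let $R=\bigcap_{j\le J}R_j$, and let $e_\kappa$ be the $(J/2)$th smallest of
$e_{0,\kappa},\dots,e_{J-1,\kappa}$. The new scaling multiplies $a_t$ by $K$
for $t\notin R$, and raises $k_c(t)$ by one if $t>e_{(c,k_c(t))}$. The levels
remain nondecreasing in $t$.

\paragraph{Implementation.}
Steps 1 and 2 of each layer are separate rounds, each with its own copy. A copy
stores each $z_{j,\kappa}(t)\Omega$, its increments over the $h$ current dyadic
intervals, and the sum of its squared increments over the finished ones. This
is enough to compute all the estimates and the rows of $F_j\Omega$, because
\begin{equation}\label{eq:LF}
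  (L(M_j)F_j)_t=\one[t\in R_j]\sum_\kappa
  M_{t\kappa}\,z_{j,\kappa}(t)\,\one[t\le e_{j,\kappa}].
\end{equation}
A quantity tested at time $t$ depends only on the first $t$ rows and on the
outcomes of earlier rounds up to time $t$. Also, $t>e_\kappa$ exactly when at
least $J/2$ layers have failed $\kappa$ by time $t$. So the new scaling at time
$t$ is known at time $t$, and all phases run concurrently. The independence,
space and precision arguments of Section~\ref{sec:stream} apply as before.

\subsection{The Candidates}

For each phase and each layer $j<J$, define
\[
  (U_j)_t=\frac{\one[t\in R_j]}{a_t}(F_j)_t,\qquad
  w_{j,c}(t)=\sum_{t'\le t}X_{t'c}(U_j)_{t'},\qquad
  v_{j,c}(t)=\frac{z_{j,(c,k)}(t)\,\one[t\le e_{j,(c,k)}]}{\beta_k},
\]
where $k=k_c(t)$ in the last expression. Stacking over $c$ gives paths $w_j$
and $v_j$ with $d$ rows, which we sketch as in~\eqref{eq:Pi}. There are two
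kinds of candidates. The first are the columns of $(\D v_j)\Pi$. The second
are, for each nonzero column $y$ of $(\D w_j)\Pi$, a vector $v\ne0$ with
$\inner{y,v}\ge\frac12\norm y_{p'}\norm v_p$. Such a $v$ is obtained from the
vector with entries $\operatorname{sign}(y_c)|y_c|^{p'-1}$ by rounding the
nonzero magnitudes down to powers of two.

\begin{lemma}\label{lem:cand}
With high probability, if every candidate has $\norm{Xv}_q\le\norm v_p$, then
in every phase and layer
\begin{equation}\label{eq:G}
  \big\lVert\big(|X_tv_j(t)|\big)_t\big\rVert_q\le g\norm{\D v_j}_{(p)}
  \qquad\text{and}\qquad
  \norm{\D w_j}_{(p')}\le g\norm{U_j}_{(q')} .
\end{equation}
\end{lemma}
\begin{proof}
Let $V=\D v_j$. Let $\widetilde U$ be the matrix whose row $t$ is
$(\one[t\in I](U_j)_t)_I$. Then $\D w_j=X^T\widetilde U$ and
$|\widetilde U_t|=\sqrt h\,|(U_j)_t|$. With high probability, $\Pi$ preserves
all row lengths of $V$, $XV$, $\widetilde U$ and $X^T\widetilde U$ within a
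factor $2$. Assume that it does.

Let $v^1,\dots,v^Q$ be the columns of $V\Pi$. They are candidates, so
\[
  \norm{XV}_{(q)}\le2\norm{XV\Pi}_{(q)}\le2\sum_l\norm{Xv^l}_q
  \le2\sum_l\norm{v^l}_p\le2Q\norm{V\Pi}_{(p)}\le4Q\norm V_{(p)} .
\]
Lemma~\ref{lem:path}(a) gives $|X_tv_j(t)|\le\sqrt h\,|X_tV|$, and the first
inequality follows.

Let $u^1,\dots,u^Q$ be the columns of $\widetilde U\Pi$. If $X^Tu^l\neq0$, its
candidate $v$ satisfies
\[
  \tfrac12\norm{X^Tu^l}_{p'}\norm v_p\le\inner{u^l,Xv}\le\norm{u^l}_{q'}\norm v_p .
\]
So $\norm{X^Tu^l}_{p'}\le2\norm{u^l}_{q'}$ for all $l$. The chain of
inequalities above, applied to $X^T$ and $\widetilde U$, now gives
$\norm{X^T\widetilde U}_{(p')}\le8Q\norm{\widetilde U}_{(q')}=g\norm{U_j}_{(q')}$.
\end{proof}

\subsection{Analysis of a Phase}

The caps $a_t^r$ and $\beta_k^s$ are chosen because of the following claim,
which converts between the exponents $q$, $2$ and $q'$.

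\begin{claim}\label{claim:caps}
Let $a_t>0$ and $y_t,f_t\ge0$.
\begin{enumerate}
\item[(a)] $\sum_t\min\{(y_t/a_t)^2,a_t^r\}\le\norm y_q^q$.
\item[(b)] If $f_t^2\le a_t^r$ for all $t$ and $\sum_tf_t^2\le1$, then
  $\norm{(f_t/a_t)_t}_{q'}\le1$.
\end{enumerate}
Both statements also hold with $(p',p,s)$ in place of $(q,q',r)$.
\end{claim}
\begin{proof}
For (a), bound the minimum by the geometric mean with weights $q/2$ and $q/r$,
which sum to $1$. For (b), $a_t\ge f_t^{2/r}$ gives $f_t/a_t\le f_t^{2/q'}$
whenever $f_t>0$.
\end{proof}

\begin{lemma}[Little is rescaled]\label{lem:few}
Suppose that~\eqref{eq:G} holds throughout a phase. Then
\[
  \sum_{t\in R}|(F_J)_t|^2\le1,\qquad
  \sum_{t\notin R}a_t^r\le4,\qquad
  \sum_{(c,k):\,e_{(c,k)}<N}\beta_k^s\le8(H+1).
\]
\end{lemma}
\begin{proof}
Since $\Lambda\ge\Lambda_*$, we have $4h(H+1)g\sqrt\theta\le1$. Let
$y^{(j)}_t=\eta\sum_{l<j}|X_tv_l(t)|$. We show by induction that
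$\norm{y^{(j)}}_q\le j/(2J)$ for $0\le j\le J$. This is trivial for $j=0$, so
suppose that it holds for some $j$.

\emph{Rows.} By~\eqref{eq:LF}, $(L(M_l)F_l)_t=\one[t\in R_l]X_tv_l(t)/a_t$.
Separating the constant coefficient gives
$|(F_l)_t|^2\le4^{-h}+(y_t^{(j)}/a_t)^2$ for all $l\le j$. By
Claim~\ref{claim:caps}(a),
\begin{equation}\label{eq:rows}
  \sum_t\min\Big\{\max_{l\le j}|(F_l)_t|^2,\ a_t^r\Big\}
  \le N4^{-h}+\norm{y^{(j)}}_q^q\le1 .
\end{equation}

\emph{Columns.} Now let $j<J$. Rows in $R_j$ are below their caps,
so~\eqref{eq:rows} and Claim~\ref{claim:caps}(b) give $\norm{U_j}_{(q')}\le1$.
Hence $\norm{\D w_j}_{(p')}\le g$. The path $\beta_kz_{j,(c,k)}$ takes the steps
of $w_{j,c}$ during the interval where $k_c(t)=k$, and is otherwise stationary.
So Lemma~\ref{lem:path}(c) gives $[z_{j,(c,k)}]\le3h[w_{j,c}]/\beta_k$. By
Claim~\ref{claim:caps}(a), for each level $k$,
\begin{equation}\label{eq:cols}
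  \sum_c\min\big\{\theta[z_{j,(c,k)}]^2,\ \beta_k^s\big\}
  \le(3hg\sqrt\theta)^{p'}\le1 .
\end{equation}

\emph{The next layer.} Let $f_{c,k}=\sqrt\theta\,[z_{j,(c,k)}]_{e_{j,(c,k)}}$.
The tests up to time $e_{j,(c,k)}$ passed, so $f_{c,k}^2\le\beta_k^s$, and
then~\eqref{eq:cols} gives $\sum_cf_{c,k}^2\le1$. By
Claim~\ref{claim:caps}(b), $\norm{(f_{c,k}/\beta_k)_c}_p\le1$ for each $k$.

The path $z_{j,(c,k)}$ vanishes until column $c$ reaches level $k$. Thus
$v_{j,c}$ is the sum over $k$ of the paths $z_{j,(c,k)}/\beta_k$, each set to
zero after time $e_{j,(c,k)}$ or after the column leaves level $k$, whichever
is first. Lemma~\ref{lem:path}(b) gives
$[v_{j,c}]\le2h\theta^{-1/2}\sum_kf_{c,k}/\beta_k$, so
$\norm{\D v_j}_{(p)}\le2h(H+1)\theta^{-1/2}$. By~\eqref{eq:G},
\[
  \norm{y^{(j+1)}-y^{(j)}}_q\le\frac\theta J\cdot g\cdot\frac{2h(H+1)}{\sqrt\theta}
  \le\frac1{2J},
\]
which completes the induction.

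A failed test means that the quantity exceeds a quarter of its cap. So the
first two conclusions follow from~\eqref{eq:rows} with $j=J$. Likewise,
by~\eqref{eq:cols}, the columns that fail in one layer have total cap at most
$4(H+1)$. A column with $e_\kappa<N$ fails in at least half of the layers,
which gives the third conclusion.
\end{proof}

\begin{lemma}[The norm halves]\label{lem:halve2}
Suppose that~\eqref{eq:G} holds throughout a phase and that
$\norm M^2\le\Lambda$. Then the matrix $M'$ of the new scaling has
$\norm{M'}^2\le\Lambda/4$.
\end{lemma}
\begin{proof}
Let $P$ be the coordinate projection onto $R$, and let
$W=J^{-1/2}P\,[M_0\mid\cdots\mid M_{J-1}]$. By Lemma~\ref{lem:L}(c),
$\norm{M_j}^2\le h^2\Lambda$, and our parameters satisfy
$J(\eta h\cdot h^2\Lambda)^2=1$. For a unit vector $u$ supported on $R$,
Lemma~\ref{lem:few} bounds the coefficients of $2^hu^TF_Ju$ by $2^h$.
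Lemma~\ref{lem:growth} with $D=h$ then gives $\norm W^2\le24h^2/\theta$.

Let $M^-_{t\kappa}=M_{t\kappa}\one[t\le e_\kappa]$ and $M^+=M-M^-$. Form $W'$
from $W$ by zeroing all $J$ versions of each column $\kappa$ after time
$e_\kappa$. At least $J/2$ layers have $e_{j,\kappa}\ge e_\kappa$, and for
these the resulting column is column $\kappa$ of $J^{-1/2}PM^-$. So
$W'W'^T\succeq\frac12(PM^-)(PM^-)^T$. By Lemma~\ref{lem:L}(c),
\[
  \norm{PM^-}^2\le2h^2\norm W^2\le48h^4\Lambda/T=\Lambda/16 .
\]
Let $\Sigma$ be the matrix that moves column $(c,k)$ to $(c,k+1)$. Then
\[
  M'=\big(P+K^{-1}(I-P)\big)\big(M^-+K^{-1}M^+\Sigma\big).
\]
Since $\norm{M^-}\le h\sqrt\Lambda$ and $\norm{M^+}\le(h+1)\sqrt\Lambda$, we
conclude that
\[
  \norm{M'}\le\norm{PM^-}+\frac{\norm{M^-}+\norm{M^+}}K
  \le\Big(\frac14+\frac{2h+1}{12h}\Big)\sqrt\Lambda\le\frac{\sqrt\Lambda}2 .
  \qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:guess}}

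Assume that all tests are valid, that the event of Lemma~\ref{lem:cand} holds,
and that every candidate has $\norm{Xv}_q\le\norm v_p$. By
Lemma~\ref{lem:halve2}, the final scaling has $\norm M^2\le\Lambda_*$. Let
$\gamma_c=\beta_{k_c(N)}$. Initially $\norm a_r^r$ and $\norm\gamma_s^s$ are at
most $1$. By Lemma~\ref{lem:few}, a phase adds at most $4K^r$ to the first and
$8(H+1)K^s$ to the second. Since $r,s\ge2$, at the end
\[
  \norm a_r\le K\sqrt{1+4H}=O(h^{3/2}),\qquad
  \norm\gamma_s\le K\sqrt{1+8H(H+1)}=O(h^2).
\]
Given any $v\in\R^d$, let $\tilde v_{(c,k)}=\beta_kv_c\one[k\le k_c(N)]$. Then
$(Xv)_t=a_t(M\tilde v)_t$ and
$\norm{\tilde v}_2^2\le2\sum_c\gamma_c^2v_c^2$. Two applications of H\"older's
inequality give
\[
  \norm{Xv}_q\le\norm a_r\norm M\norm{\tilde v}_2
  \le\sqrt{2\Lambda_*}\,\norm a_r\norm\gamma_s\norm v_p=O(h^9)\norm v_p ,
\]
as required. \qed

\section{Lower Bound for $q>2$}

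\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We adapt the standard reduction from set disjointness to frequency moments. Let
$m=\lfloor d^{q/2}\rfloor$. By Fact~\ref{fact:chevet}, there is a matrix
$G\in\{\pm1\}^{m\times d}$ with $\norm G_{2\to q}\le3\sqrt{qd}$. As $p\ge2$,
this gives $\norm G_{p\to q}\le3\sqrt q\,d^{1-1/p}$.

Let $k=\lceil(4\sqrt q\,\alpha)^q\rceil$. We may assume $k\le m$, since
otherwise the bound is trivial. Given an instance of $k$-player disjointness on
$[m]$, each player in turn inserts the rows of $G$ indexed by their set and
passes on the memory state. If the sets are disjoint, then $X$ consists of
distinct rows of $G$, and $\norm X_{p\to q}\le3\sqrt q\,d^{1-1/p}$. If they
share an element $i$, then $v=G_i^T$ shows that
$\norm X_{p\to q}\ge k^{1/q}d^{1-1/p}\ge4\sqrt q\,\alpha\,d^{1-1/p}$. An
estimate in $[\norm X_{p\to q}/\alpha,\norm X_{p\to q}]$ separates the two
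cases. By Fact~\ref{fact:disj}, some state has $\Omega(m/k^2)$ bits.
\end{proof}

\appendix
\section{Standard Facts}

\begin{fact}[Markov's inequality; see~\cite{BE95}]\label{fact:markov}
If a real polynomial $f$ of degree at most $D$ has $|f|\le B$ on a closed
interval of length $\ell$, then $|f'|\le2BD^2/\ell$ on that interval.
\end{fact}

\begin{fact}[\cite{Ach03}]\label{fact:jl}
There is a constant $c>0$ such that, for any row vector $y$ and a uniformly
random sign matrix $\Omega$ with $Q$ columns,
$\norm{y\Omega}^2/Q\in[0.9,1.1]\cdot\norm y^2$ with probability at least
$1-2e^{-cQ}$.
\end{fact}

\begin{fact}[\cite{Ind06}]\label{fact:stable}
Let $1\le q\le2$, and let $G$ be an $O(\log N)\times N$ matrix of independent
$q$-stable variables, stored with $O(\log N)$ bits each. For any fixed
$y\in\R^N$, a fixed multiple of the median of the numbers $|(Gy)_l|$ is within
a factor $2$ of $\norm y_q$, except with probability $N^{-C}$. Here $C$ is any
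desired constant.
\end{fact}

\begin{fact}[Chevet--Gordon~\cite{Gor85}]\label{fact:chevet}
For $2\le q<\infty$, a standard Gaussian $m\times d$ matrix $G$ has
$\mathbb{E}\norm G_{2\to q}\le\sqrt q\,m^{1/q}+\sqrt d$. By Jensen's
inequality, a uniformly random sign matrix satisfies the same bound multiplied
by $\sqrt{\pi/2}$.
\end{fact}

\begin{fact}[\cite{Gro09}]\label{fact:disj}
Suppose that $k$ players hold subsets of $[m]$ that are either pairwise
disjoint, or have one element common to all and are otherwise pairwise
disjoint. Deciding which case holds with probability $2/3$ takes $\Omega(m/k)$
bits of communication in total.
\end{fact}

\end{document}
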